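\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\BoC}{\mathbf{C}}
\newcommand{\BoN}{\mathbf{N}}
\newcommand{\BoQ}{\mathbf{Q}}
\newcommand{\BoZ}{\mathbf{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\FM}{\mathfrak{M}}
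\newcommand{\FL}{\mathfrak{L}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\hn}{\widehat{\mathfrak{n}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\BPS}{\mathcal{BPS}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\bfU}{\mathbf{U}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tr}{Tr}

\title[Preprojective CoHAs beyond the less perverse degeneration]{Preprojective CoHAs beyond the less perverse degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The cohomological Hall algebra of a preprojective algebra is the enveloping algebra of the affinized BPS Lie algebra. Hennecart and Jindal computed the leading term of its Lie bracket for the less perverse filtration, and left the bracket itself open. We determine the whole bracket for every quiver, both non-equivariantly and for any torus preserving the symplectic form. The affinized BPS Lie algebra is realized by the polar parts of explicit symmetric rational functions, on which the bracket is given by one closed formula. We deduce the expansion of the bracket to all orders along the less perverse filtration. It has one term for Dynkin quivers, two terms for extended Dynkin quivers, and infinitely many for all other connected quivers. The cohomological Hall algebra is isomorphic to its degeneration, as a graded algebra, only in Dynkin type.
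\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $Q$ be a finite quiver, possibly with loops and multiple arrows. The Borel--Moore homology of the stack of representations of its preprojective algebra $\Pi_Q$ is an associative algebra $\CA$, the cohomological Hall algebra (CoHA) \cite{SV,YZ}. By dimensional reduction it is also the critical CoHA \cite{KS} of the triple quiver with its cubic potential. It contains the BPS Lie algebra $\fn$ \cite{DM,DavLess}, whose graded dimensions are the Kac polynomials of $Q$ and which is the positive half of a generalized Kac--Moody algebra \cite{DHS}. Let $u$ be the first Chern class of a positive determinant line bundle. The \emph{affinized BPS Lie algebra} $\hn=\fn[u]\subset\CA$ is closed under commutators, and $\CA=\bfU(\hn)$; see \cite{DavAff} and \cite[\S4]{HJ}. Describing $\CA$ therefore amounts to computing the bracket of $\hn$.

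Outside Dynkin type, this has been done for the Jordan quiver \cite{DavAff} and for cyclic quivers \cite{Jin}. For arbitrary $Q$, Hennecart and Jindal \cite[Theorem~1.1]{HJ} found the leading term: for $v\in\fn_\dd$ and $v'\in\fn_\ee$,
\begin{equation}\label{eq:HJ}
[vu^m,v'u^n]=\frac{\abs{\dd}^m\abs{\ee}^n}{\abs{\dd+\ee}^{m+n}}\,[v,v']\,u^{m+n}+(\text{lower powers of }u).
\end{equation}
Thus the associated graded algebra $\Gr^{\FL}\CA$ for the less perverse filtration is the enveloping algebra of a current algebra. They point out in \cite[\S4.2]{HJ} that the bracket before degeneration is unknown. The purpose of this paper is to compute it.

\subsection{Main results}\label{subsection:main}

Let $T$ be a torus, possibly trivial, which scales each arrow $a$ of $Q$ with a weight $t_a$ and the opposite arrow $a^*$ with weight $-t_a$. Put $\kk=\rmH_T^*(\mathrm{pt})$ and let $K$ be its fraction field. We write $\CA^T$, $\fn^T$ and $\hn^T=\fn^T[u]$ for the equivariant versions of the objects above. We call $T$ \emph{admissible} if $t_a\neq0$ for every loop $a$. If $Q$ has no loops, every $T$ is admissible.

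For $\dd\in\BoN^{Q_0}$, let $X_\dd$ be a set of variables with $d_i$ variables of colour $i$ for each vertex $i$, and let $W_\dd=\prod_i\mathfrak S_{d_i}$. The ring of tautological classes $\Lambda_\dd=\kk[X_\dd]^{W_\dd}$ acts on $\CA^T_\dd$. For variables $x,y$ of colours $i,j$, put
\begin{align*}
\phi(x,y)&=\frac{\bigl(-(x-y)^2\bigr)^{\delta_{ij}}}{\prod_{a\colon i\to j}(y-x+t_a)\prod_{a\colon j\to i}(x-y+t_a)},\\
r(x,y)&=\partial_x\log\phi(x,y)=\frac{2\delta_{ij}}{x-y}-\sum_{a\colon i\to j}\frac1{x-y-t_a}-\sum_{a\colon j\to i}\frac1{x-y+t_a}.
\end{align*}
Since $\phi(x,y)=\phi(y,x)$, we may define $\Phi_\dd$ as the product of $\phi(x,y)$ over the unordered pairs of distinct variables in $X_\dd$.

Let $\CR_\dd$ be the space of $W_\dd$-invariant rational functions of $X_\dd$ over $K$ whose poles lie on hyperplanes $x-y=c$, with $c\in K$. For $R\in\CR_\dd$ and $S\in\CR_\ee$, put
\begin{equation}\label{eq:bracket}
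R\cdot S=\sum_{I\sqcup J}R(I)S(J),\qquad
\{R,S\}=\sum_{I\sqcup J}R(I)S(J)\sum_{x\in I,\ y\in J}r(x,y).
\end{equation}
The sums run over the decompositions $X_{\dd+\ee}=I\sqcup J$ in which $I$ has $d_i$ variables of colour $i$. Let $\CR_+=\bigoplus_{\dd\neq0}\CR_\dd$. The quotient
\[
\fp=\CR_+/(\CR_+\cdot\CR_+)
\]
is a Lie algebra under $\{-,-\}$. We call the image $\pi(R)\in\fp$ of $R$ its \emph{polar part}. It is computed by expanding $R$ in partial fractions and keeping the terms whose poles connect all the variables (Lemma~\ref{lemma:normal}).

\begin{theorem}[=Theorem~\ref{theorem:model}+Corollary~\ref{corollary:all_tori}]\label{theorem:main1}
Let $Q$ be any quiver and let $T$ be admissible. There is an isomorphism of Lie algebras
\[
\hn^T\xrightarrow{\ \sim\ }\bigoplus_{\dd\neq0}\pi(\Lambda_\dd\Phi_\dd)\subset\fp,
\]
which is $\Lambda_\dd$-linear in dimension $\dd$. The left side carries the commutator of the CoHA and the right side carries the bracket \eqref{eq:bracket}. The algebra $\CA^T$ is the enveloping algebra over $\kk$ of this Lie algebra.

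If $T$ is not admissible, then $\hn^T$ and $\CA^T$ are obtained by adding a new parameter $t$ to the weight of every loop, applying the above, and reducing modulo $t$.
\end{theorem}

We next complete formula \eqref{eq:HJ}. Write $u=\sum_{x\in X_\dd}\theta_xx$, where the positive integer $\theta_x=\theta_i$ depends only on the colour $i$ of $x$. Put $\abs{\dd}=\sum_i\theta_id_i$ and $z=u/\abs{\dd}\in\Lambda_\dd$. For $v\in\fn^T_\dd$ and $v'\in\fn^T_\ee$, define
\begin{equation}\label{eq:Bk}
B_k(v,v')=\sum_{j=0}^k(-1)^j\binom kj\,[vz^{k-j},v'z^j].
\end{equation}
Thus $B_0$ is the BPS bracket. Given $\eta\in\BoQ^{Q_0}$, consider the tautological classes
\[
L=\sum_x\eta_x(x-z),\qquad M=\sum_x\theta_x(x-z)^2.
\]
For $N\in\{L,M\}$, put $(D_NB)(v,v')=NB(v,v')-B(Nv,v')-B(v,Nv')$.

\begin{theorem}[=Theorem~\ref{theorem:expansion}]\label{theorem:main2}
For any $Q$ and $T$, the operations $B_k$, $L$ and $M$ preserve $\fn^T$, and
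\begin{equation}\label{eq:expansion}
[vu^m,v'u^n]=\frac{\abs{\dd}^m\abs{\ee}^n}{\abs{\dd+\ee}^{m+n}}\sum_{k=0}^{m+n}C_k\,B_k(v,v')\,u^{m+n-k},
\qquad\sum_kC_kw^k=(1+\abs{\ee}w)^m(1-\abs{\dd}w)^n.
\end{equation}
On $\fn^T_\dd\otimes\fn^T_\ee$ we have
\begin{equation}\label{eq:recursion}
\frac{\abs{\ee}\,(\eta\cdot\dd)-\abs{\dd}\,(\eta\cdot\ee)}{\abs{\dd+\ee}}\,B_{k+1}=D_LB_k,\qquad
\frac{\abs{\dd}\abs{\ee}}{\abs{\dd+\ee}}\,B_{k+2}=D_MB_k.
\end{equation}
\end{theorem}

As a consequence, the whole CoHA can be rebuilt from the BPS Lie algebra of a framed quiver and a single operator $L$ (Corollary~\ref{corollary:reconstruction}). The last theorem measures how much the degeneration forgets. We count the Jordan quiver as extended Dynkin.

\begin{theorem}[=Theorem~\ref{theorem:trichotomy}+Corollary~\ref{corollary:nontrivial}]\label{theorem:main3}
Let $Q$ be connected and let $T$ be trivial.
\begin{enumerate}
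\item If $Q$ is Dynkin, then $B_k=0$ for all $k\geq1$.
\item If $Q$ is extended Dynkin, then $B_1\neq0$ and $B_k=0$ for all $k\geq2$.
\item In all other cases, $B_k\neq0$ for every $k$.
\end{enumerate}
The $\BoN^{Q_0}\times\BoZ$-graded algebras $\CA$ and $\Gr^{\FL}\CA$ are isomorphic if and only if $Q$ is Dynkin.
\end{theorem}

Part (1) is contained in \cite[Proposition~5.11]{HJ} and is stated for comparison.

Besides \cite{HJ}, the closest work is that of Jindal and Negu\c t \cite{JN1,JN2}. For a torus scaling the symplectic form with a weight $\hbar\neq0$, they describe the BPS Lie algebra and the loop-nilpotent CoHA inside a shuffle algebra. They also find generators of the latter, prove that it is supercommutative modulo $\hbar$, and show that its BPS Lie algebra is $\hbar$ times the usual one. Our Propositions~\ref{proposition:nilpotent} and~\ref{proposition:classical} are versions of these results, which we prove in the form we need. At $\hbar=0$ the shuffle morphism kills every commutator (Remark~\ref{remark:shuffle}). We recover the bracket by linearizing the Poisson structure on the classical limit of the loop-nilpotent CoHA, in the spirit of the Drinfeld--Gavarini duality \cite{Gav}, and by showing that polar parts detect this linearization.

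Theorem~\ref{theorem:main1} implies that $\hn_\dd$ is a cyclic $\Lambda_\dd$-module. That fact is due to Davison and Hennecart \cite{DH}, who show that the reduced virtual class is a generator. The specialization argument in Proposition~\ref{proposition:lower} goes back to Feigin and Stoyanovsky \cite{FS}. Hua's formula, which we use alongside it, also enters the work on Coulomb branches discussed in \cite[\S1.5]{JN2}. Quotients like $\fp$ are familiar from hyperplane arrangements \cite{BV}, and the expansions in Proposition~\ref{proposition:indecomposable} are modelled on vertex coproducts \cite{DoM,JKL}. We do not prove an analogue of Theorem~\ref{theorem:main1} for general $2$-Calabi--Yau categories; see Remark~\ref{remark:2CY}.

\subsection{Conventions and Notations}
\begin{enumerate}
\item Cohomology has rational coefficients. The Euler form of $Q$ is $\langle\dd,\ee\rangle=\sum_id_ie_i-\sum_{a\colon i\to j}d_ie_j$, its symmetrization is $(-,-)$, and $\alpha_i$ is the $i$th basis vector of $\BoN^{Q_0}$. For a variable $x$ of colour $i$ we write $\alpha_x=\alpha_i$.
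\item The Kac polynomial in dimension $\dd$ is $A_\dd(q)$. It is nonzero exactly when $\dd$ is a positive root \cite{Kac}.
\item The \emph{weight} of a cohomology class is half its degree. The variables $x$ and the equivariant parameters have weight $1$. For a vector space $V$ graded by dimension vector and weight, $\ch V=\sum\dim_{\BoQ}(V_{\dd,n})\,q^n\zeta^\dd$. Inequalities between such series are coefficientwise, and $\Exp$ is the plethystic exponential.
\item The CoHA product is twisted by $(-1)^{\psi(\dd,\ee)}$ as in \cite[\S2.7]{HJ}, with $\psi(\dd,\ee)=\sum_{a\colon j\to i}d_ie_j$. Any other valid twist differs from this one by a symmetric form $b$ modulo $2$. The two algebras are identified by multiplying dimension $\dd$ by $(-1)^{\sum_ib_{ii}\binom{d_i}2+\sum_{i<j}b_{ij}d_id_j}$.
\end{enumerate}

\section{The Lie algebra of polar parts}

In this section $T$ is admissible.

\subsection{A Poisson algebra of rational functions}

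Let $\CR=\bigoplus_\dd\CR_\dd$, with $\CR_0=K$. For variables $x,y$ of colours $i,j$, put
\[
\rho(x,y)=\Bigl(1+\frac\hbar{x-y}\Bigr)^{\delta_{ij}}\prod_{a\colon j\to i}\Bigl(1-\frac\hbar{x-y+t_a}\Bigr).
\]
Define a product on $\CR[\hbar]$ by
\begin{equation}\label{eq:star}
R*S=\sum_{I\sqcup J}R(I)S(J)\prod_{x\in I,\ y\in J}\rho(x,y).
\end{equation}

\begin{lemma}\label{lemma:poisson}
The product $*$ is associative. We have $R*S\equiv R\cdot S$ modulo $\hbar$, and $R*S-S*R\equiv\hbar\{R,S\}$ modulo $\hbar^2$. Hence $\CR$ is a Poisson algebra and $\fp$ is a Lie algebra.
\end{lemma}
\begin{proof}
Both bracketings of a triple product give the sum over decompositions $I_1\sqcup I_2\sqcup I_3$, with one factor $\rho(x,y)$ for each $x\in I_l$ and $y\in I_{l'}$ with $l<l'$. The congruences follow from $\rho\equiv1$ modulo $\hbar$ and $\rho(x,y)-\rho(y,x)\equiv\hbar\,r(x,y)$ modulo $\hbar^2$. By the Leibniz rule, $\CR_+^2$ is a Lie ideal of $\CR_+$.
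\end{proof}

\subsection{Partial fractions}

For an ordered set of variables $X=\{x_1,\dots,x_n\}$, let $P(X)$ be the $K$-algebra generated by the $x_j$ and the functions $(x_j-x_l-c)^{-1}$, for $j\neq l$ and $c\in K$. Thus $\CR_\dd=P(X_\dd)^{W_\dd}$. A \emph{forest monomial} is a product $b_1\cdots b_n$ in which each $b_j$ is either $x_j^m$ with $m\geq0$, or $(x_j-x_l-c)^{-m}$ with $l>j$ and $m\geq1$. Joining $j$ to $l$ in the second case gives a forest on $X$. We call the monomial a \emph{tree monomial} if this forest is connected.

\begin{lemma}\label{lemma:normal}
The forest monomials form a basis of $P(X)$. For $\dd\neq0$, an element of $\CR_\dd$ has zero polar part if and only if no tree monomial occurs in its expansion.
\end{lemma}
\begin{proof}
Take the partial fraction expansion in $x_1$. It is unique. Its coefficients lie in $P(X\smallsetminus\{x_1\})$, because the difference of two distinct poles is invertible in that ring. The first claim follows by induction.

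A product of forest monomials on two disjoint sets is a forest monomial on their union. So the disconnected forest monomials span $\sum P(I)P(J)$, where the sum is over decompositions of $X_\dd$ into two nonempty sets. By averaging over $W_\dd$, the invariant part of this sum is $(\CR_+^2)_\dd$.
\end{proof}

In particular $(\CR_+^2)_\dd$ is stable under multiplication by symmetric polynomials, so $\fp_\dd$ is a $\Lambda_\dd$-module.

\subsection{The subalgebra generated by the functions $\Phi_\dd$}

Let $\CS\subset\CR$ be the $\kk$-subalgebra generated by the spaces $\Lambda_\dd\Phi_\dd$. It is spanned by the functions
\begin{equation}\label{eq:RF}
R_F=\sum_{I_1\sqcup\dots\sqcup I_p}F(I_1,\dots,I_p)\,\Phi(I_1)\cdots\Phi(I_p),\qquad F\in\Lambda_{\dd^1}\otimes_\kk\dots\otimes_\kk\Lambda_{\dd^p}.
\end{equation}
Let $g_i$ be the number of loops at $i$. We give a homogeneous function $R\in\CS_\dd$ the weight $\deg R+\sum_i(1-g_i)d_i$. This is an algebra grading, and $\Phi_\dd$ has weight $\langle\dd,\dd\rangle$.

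Put $(q)_\dd=\prod_i\prod_{j=1}^{d_i}(1-q^j)$. Hua's formula \cite{Hua}, with $q$ replaced by $q^{-1}$ and with multipartitions recorded by their columns, reads
\begin{equation}\label{eq:hua}
\mathsf H\coloneqq\sum_{\dd^1\geq\dd^2\geq\cdots}\ \prod_{l\geq1}\frac{q^{\langle\dd^l,\dd^l\rangle}\zeta^{\dd^l}}{(q)_{\dd^l-\dd^{l+1}}}
=\Exp\Bigl(\frac q{1-q}\sum_{\dd\neq0}A_\dd(q^{-1})\zeta^\dd\Bigr).
\end{equation}
The sum is over the componentwise weakly decreasing sequences in $\BoN^{Q_0}$ which are eventually zero.

\begin{proposition}\label{proposition:lower}
We have $\ch\CS\geq\ch(\kk)\,\mathsf H$.
\end{proposition}
\begin{proof}
Fix $\dd$, and let $\lambda=(\dd^1\geq\dots\geq\dd^p)$ be a sequence with sum $\dd$. For each $i$ and $l$, form $d^l_i-d^{l+1}_i$ clusters of $l$ variables of colour $i$, so that the clusters partition $X_\dd$. Let $\sigma_\lambda$ be the specialization which replaces all the variables of each cluster by one new variable. Since loops have nonzero weights, no denominator of $\Phi_\dd$ is sent to zero. So $\sigma_\lambda$ is defined on $\CS_\dd$.

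Consider $R_F$ of type $\lambda$, and a second sequence $\mu=(\ee^1\geq\ee^2\geq\cdots)$ with sum $\dd$. The function $\Phi(I)$ vanishes when two variables of the same colour in $I$ are set equal. A term of \eqref{eq:RF} therefore survives $\sigma_\mu$ only if each $I_l$ meets each cluster at most once. In that case a cluster of size $s$ meets $I_1\cup\dots\cup I_n$ in at most $\min(s,n)$ elements. Summing over the clusters gives
\[
\dd^1+\dots+\dd^n\leq\ee^1+\dots+\ee^n\qquad\text{for all }n.
\]
We write $\lambda\preceq\mu$ for this partial order.

If $\mu=\lambda$, all these inequalities are equalities. A cluster of size $s$ then meets exactly $I_1,\dots,I_s$. Let $Y_l$ be the set of new variables attached to the clusters of size $l$, and put $Y_{\geq l}=\bigcup_{s\geq l}Y_s$. We obtain
\[
\sigma_\lambda(R_F)=c_\lambda\,F(Y_{\geq1},\dots,Y_{\geq p})\prod_l\Phi(Y_{\geq l})
\]
for a positive integer $c_\lambda$. The power sums of $Y_l$ are the differences of those of $Y_{\geq l}$ and $Y_{\geq l+1}$. So $F\mapsto F(Y_{\geq1},\dots,Y_{\geq p})$ is a graded surjection onto $\bigotimes_l\Lambda_{\dd^l-\dd^{l+1}}$.

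For each $\lambda$, choose homogeneous polynomials $F$ lifting a $\BoQ$-basis of this tensor product. The resulting $R_F$, for all $\lambda$ together, are linearly independent. Indeed, given a nontrivial relation, we reach a contradiction by applying $\sigma_\lambda$ for a $\preceq$-minimal $\lambda$ occurring in it. Since $R_F$ has weight $\deg F+\sum_l\langle\dd^l,\dd^l\rangle$, the span of these elements has character $\ch(\kk)\,\mathsf H$.
\end{proof}

\begin{proposition}\label{proposition:indecomposable}
The natural map $K\otimes_\kk(\CS_+/\CS_+^2)\to\fp$ is injective.
\end{proposition}
\begin{proof}
Let $\CS'=K\CS\cong K\otimes_\kk\CS$ and $\mathfrak l=\pi(\CS'_+)$. We must show that $\CS'\cap\CR_+^2=(\CS'_+)^2$. Extend $\pi$ by zero on $\CR_0$.

For $\ell\geq2$, define $\Delta_\ell\colon\CR\to\CR^{\otimes\ell}(\!(s^{-1})\!)$ as follows. The component of $\Delta_\ell(R)$ in dimensions $(\dd^1,\dots,\dd^\ell)$ is the expansion at $s=\infty$ of
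\[
R(X_{\dd^1}+s,\ X_{\dd^2}+2s,\ \dots,\ X_{\dd^\ell}+\ell s).
\]
A denominator involving two different blocks expands as a series with polynomial coefficients, so this is well defined. A decomposition $I\sqcup J$ of all the variables is the same as a decomposition of each block, so $\Delta_\ell$ is an algebra morphism. Each component of $\Delta_\ell(f\Phi_\dd)$ is $\Phi_{\dd^1}\otimes\dots\otimes\Phi_{\dd^\ell}$ times a series of polynomials which are symmetric in each block. Hence $\Delta_\ell(\CS')\subset(\CS')^{\otimes\ell}(\!(s^{-1})\!)$. Let $\Theta_\ell\colon\CR\to\fp^{\otimes\ell}$ be the coefficient of $s^0$ in $\pi^{\otimes\ell}\Delta_\ell$. Then $\Theta_\ell(\CS')\subset\mathfrak l^{\otimes\ell}$.

Let $R_1,\dots,R_p\in\CR_+$. Every component of $\Delta_\ell(R_j)$ has at least one tensor slot in $\CR_+$. A product of such components survives $\pi^{\otimes\ell}$ only if each of the $\ell$ slots receives exactly one factor from $\CR_+$. This is impossible if $p>\ell$. If $p=\ell$, each $R_j$ must lie entirely in one slot, say the $l$th. It then appears as $R_j(X+ls)$, a polynomial in $s$ with constant term $R_j$. Therefore
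\[
\Theta_\ell(\CR_+^{\ell+1})=0,\qquad
\Theta_\ell(R_1\cdots R_\ell)=\sum_{\sigma\in\mathfrak S_\ell}\pi(R_{\sigma(1)})\otimes\dots\otimes\pi(R_{\sigma(\ell)}).
\]

Now let $R\in\CS'\cap\CR_+^\ell$. Its class modulo $\CR_+^{\ell+1}$ is the image of some $P\in\Sym^\ell\fp$ under multiplication. The symmetrization of $P$ is $\Theta_\ell(R)$, which lies in $\mathfrak l^{\otimes\ell}$. So $P\in\Sym^\ell\mathfrak l$, and
\[
\CS'\cap\CR_+^\ell\subset(\CS'_+)^\ell+(\CS'\cap\CR_+^{\ell+1}).
\]
We conclude by iterating from $\ell=2$, since $\CR_+^\ell$ vanishes in dimension $\dd$ for $\ell>\sum_id_i$.
\end{proof}

\section{The cohomological Hall algebra of the triple quiver}

\subsection{Cohomological integrality}

The triple quiver $\tilde Q$ is the double quiver $\overline Q$ with an extra loop $\omega_i$ at each vertex. Its potential is $\tilde W=(\sum_i\omega_i)\sum_a[a,a^*]$. Let $\FM_{\tilde Q}$ be the stack of representations and $\mathtt{JH}\colon\FM_{\tilde Q}\to\CM_{\tilde Q}$ its good moduli space. Let $\varphi$ be the perverse exact vanishing cycle functor of $\Tr(\tilde W)$.

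Let $T'$ be a torus scaling the arrows and preserving $\tilde W$. The complex $\mathtt{JH}_*\varphi\BoQ^{\mathrm{vir}}$ is a $T'$-equivariant algebra object for the convolution $\boxdot$ along direct sums. Its equivariant cohomology, with the twisted product, is $\CA^{T'}$. Its first perverse cohomology sheaf is $\BPS_{\tilde Q,\tilde W}$, and $\fn^{T'}=\rmH^*_{T'}(\BPS_{\tilde Q,\tilde W}[-1])$. We use the following results of Davison--Meinhardt and Davison \cite{DM,DavInt,DavAff}; see also \cite[Theorem~2.2, Corollary~2.3, Lemma~3.2, Proposition~7.1]{HJ}.

\begin{theorem}\label{theorem:known}
Put $\kk'=\rmH^*_{T'}(\mathrm{pt})$.
\begin{enumerate}
\item The $\kk'$-module $\fn^{T'}_\dd$ is free, lies in even degrees, and has graded rank $A_\dd(q^{-1})$.
\item Multiplication of symmetric tensors gives an isomorphism $\Sym_\boxdot(\BPS_{\tilde Q,\tilde W}[-1]\otimes\BoQ[u])\to\mathtt{JH}_*\varphi\BoQ^{\mathrm{vir}}$, and hence an isomorphism of $\kk'$-modules $\Sym_{\kk'}(\fn^{T'}[u])\to\CA^{T'}$.
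\item For a subtorus $T''\subset T'$, the algebra $\CA^{T''}$ and its subspace $\fn^{T''}$ are obtained from $\CA^{T'}$ and $\fn^{T'}$ by base change along $\kk'\to\rmH^*_{T''}(\mathrm{pt})$.
\item The complex $\BPS_{\tilde Q,\tilde W}[-1]$ is the pushforward of $\BPS_{\Pi_Q}\boxtimes\BoQ_{\mathbf A^1}$ along the embedding $\CM_{\overline Q}\times\mathbf A^1\to\CM_{\tilde Q}$ which lets all the $\omega_i$ act by the same scalar.
\end{enumerate}
\end{theorem}

Let $\tilde T=T\times\BoC^*$ act on $a$, $a^*$, $\omega_i$ with weights $t_a$, $\hbar-t_a$, $-\hbar$, and write $\tilde\CA=\CA^{\tilde T}$. Let $V_\ell\subset\tilde\CA$ be the image of $\Sym^\ell_{\kk[\hbar]}(\fn^{\tilde T}[u])$. By Theorem~\ref{theorem:known}, each $V_\ell$ is free over $\kk[\hbar]$, and
\[
\tilde\CA=\bigoplus_{\ell\geq0}V_\ell,\qquad\tilde\CA/\hbar\tilde\CA=\CA^T,\qquad V_1/\hbar V_1=\hn^T.
\]

\subsection{The shuffle morphism}

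There is a natural transformation from $\varphi$ to restriction to the zero fibre of $\Tr(\tilde W)$. This fibre is a cone, so we obtain $\Lambda_\dd[\hbar]$-linear maps $\xi\colon\tilde\CA_\dd\to\Lambda_\dd[\hbar]$. They form an algebra morphism to the CoHA of $\tilde Q$ with zero potential \cite{BD,JN1}. Under dimensional reduction this is the shuffle morphism of \cite{SV,YZ}. By the shuffle formula of \cite{KS}, for $b\in\tilde\CA_\dd$ and $b'\in\tilde\CA_\ee$ we have
\[
\xi(bb')=(-1)^{\psi(\dd,\ee)}\sum_{I\sqcup J}\xi(b)(I)\,\xi(b')(J)\prod_{\substack{x\in I\\y\in J}}\Bigl[\Bigl(\frac{y-x-\hbar}{y-x}\Bigr)^{\delta_{ij}}\prod_{a\colon i\to j}(y-x+t_a)\prod_{a\colon j\to i}(y-x+\hbar-t_a)\Bigr],
\]
where $i,j$ denote the colours of $x,y$. We do not use any injectivity property of $\xi$.

The sign is absorbed by replacing each factor $y-x+\hbar-t_a$ by its negative. Let $E_\dd$ be the product of the denominators of the $\phi(x,y)$, as written in \S\ref{subsection:main}, over all unordered pairs in $X_\dd$. Comparing with \eqref{eq:star}, we see that
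\begin{equation}\label{eq:nu}
\nu\colon\tilde\CA\to(\CR[\hbar^{\pm1}],*),\qquad\nu(b)=\frac{\xi(b)}{(-\hbar)^{\sum_id_i}E_\dd}\quad(b\in\tilde\CA_\dd),
\end{equation}
is an algebra morphism.

\subsection{Loop-nilpotent classes}

\begin{proposition}[cf.\ \cite{JN2}]\label{proposition:nilpotent}
The submodule $\CB=\bigoplus_{\ell\geq0}\hbar^\ell V_\ell$ is a subalgebra of $\tilde\CA$, and $\CB_\dd$ is stable under $\Lambda_\dd$. It contains a class $m_\dd\in\CB_\dd$ of weight $\langle\dd,\dd\rangle$ such that $\nu(m_\dd)\in\Phi_\dd+\hbar\CR_\dd[\hbar]$.
\end{proposition}
\begin{proof}
Let $\imath$ be the inclusion of the closed submonoid of $\CM_{\tilde Q}$ on which all the $\omega_i$ are nilpotent. A direct sum lies in it if and only if both summands do. By base change, $\imath_*\imath^!$ is therefore a symmetric monoidal functor and $\imath_*\imath^!\to\mathrm{id}$ is a monoidal transformation. We obtain an algebra morphism
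\[
\tilde\CA^{\mathrm{nil}}\coloneqq\rmH^*_{\tilde T}(\imath^!\mathtt{JH}_*\varphi\BoQ^{\mathrm{vir}})\to\tilde\CA
\]
which commutes with tautological classes. We claim that its image is $\CB$.

Put $\fn^{\mathrm{nil}}=\rmH^*_{\tilde T}(\imath^!\BPS_{\tilde Q,\tilde W}[-1])$. By Theorem~\ref{theorem:known}(4), this is a shifted copy of $\fn^{\tilde T}$, and $\fn^{\mathrm{nil}}\to\fn^{\tilde T}$ is the Gysin map of $\{0\}\subset\mathbf A^1$. That map is multiplication by $-\hbar$. Now apply $\imath^!$ to Theorem~\ref{theorem:known}(2). Since $\fn^{\mathrm{nil}}$ is free, the K\"unneth formula shows that symmetrized products identify $\Sym_{\kk[\hbar]}(\fn^{\mathrm{nil}}[u])$ with $\tilde\CA^{\mathrm{nil}}$. This proves the claim.

Let $\jmath\colon\FM_{\overline Q,\dd}\to\FM_{\tilde Q,\dd}$ be the locus $\omega=0$, of codimension $n=\sum_id_i^2$. The potential vanishes on it, so $\varphi\jmath_*\BoQ=\jmath_*\BoQ$. Applying $\varphi$ to the Gysin morphism gives $\jmath_*\BoQ[-2n]\to\varphi\BoQ$. Let $m_\dd$ be the image of $1$. The source is supported where $\omega$ is nilpotent, so $m_\dd$ comes from $\tilde\CA^{\mathrm{nil}}$. Its degree is $2n-\dim\FM_{\tilde Q,\dd}=2\langle\dd,\dd\rangle$.

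By naturality, $\xi(m_\dd)$ is the Euler class of the normal bundle of $\jmath$. This is the product of $y-x-\hbar$ over all ordered pairs $(x,y)$ of variables of the same colour. The pairs with $x=y$ contribute $(-\hbar)^{\sum_id_i}$. The other pairs contribute the numerator of $\Phi_\dd$, modulo $\hbar$.
\end{proof}

\section{The affinized BPS Lie algebra}

\subsection{The classical limit of the loop-nilpotent CoHA}

\begin{proposition}\label{proposition:classical}
Let $T$ be admissible. Then $\nu(\CB)\subset\CR[\hbar]$, and setting $\hbar=0$ induces an isomorphism of algebras $\bar\nu\colon\CB/\hbar\CB\to\CS$.
\end{proposition}
\begin{proof}
Let $\CB'\subset\CB$ be the $\kk[\hbar]$-subalgebra generated by the spaces $\Lambda_\dd m_\dd$. By Proposition~\ref{proposition:nilpotent} and Lemma~\ref{lemma:poisson}, $\nu(\CB')\subset\CR[\hbar]$, and setting $\hbar=0$ gives a graded surjection $\CB'/\hbar\CB'\to\CS$.

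As a graded module, $\CB$ is $\Sym_{\kk[\hbar]}(\hbar\,\fn^{\tilde T}[u])$. Theorem~\ref{theorem:known}(1) and \eqref{eq:hua} give $\ch\CB=\ch(\kk)\,\mathsf H/(1-q)$. Multiplication by $\hbar$ is injective on $\CB'$. With Proposition~\ref{proposition:lower}, we find
\[
\frac{\ch\CS}{1-q}\leq\frac{\ch(\CB'/\hbar\CB')}{1-q}=\ch\CB'\leq\ch\CB=\frac{\ch(\kk)\,\mathsf H}{1-q}\leq\frac{\ch\CS}{1-q}.
\]
All coefficients are finite, and equality holds throughout. Hence $\CB'=\CB$ and the surjection is bijective.
\end{proof}

\subsection{The Lie bracket}

We have $\CB_+\subset\hbar\tilde\CA$. For $\dd\neq0$ we may therefore define
\[
\one_\dd=(\hbar^{-1}m_\dd\bmod\hbar)\in\CA^T_\dd,\qquad\kappa\colon\Lambda_\dd\to\CA^T_\dd,\quad f\mapsto f\,\one_\dd.
\]
The class $\one_\dd$ has weight $\langle\dd,\dd\rangle-1$ and is compatible with restriction to subtori of $T$.

\begin{theorem}\label{theorem:model}
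Let $T$ be admissible. Then $\kappa(\Lambda_\dd)=\hn^T_\dd$, the space $\hn^T$ is closed under commutators, and $\kappa(f)\mapsto\pi(f\Phi_\dd)$ is a well-defined injective morphism of Lie algebras $\hn^T\to\fp$. Moreover, $\kappa(f)=0$ if and only if $f\Phi_\dd\in\CS_+^2$.
\end{theorem}
\begin{proof}
Consider the map
\[
\gamma\colon\CB_+=\bigoplus_{\ell\geq1}\hbar^\ell V_\ell\to\CA^T,\qquad b\mapsto\hbar^{-1}b\bmod\hbar.
\]
Its image is $V_1/\hbar V_1=\hn^T$. Its kernel is $\hbar^2V_1\oplus\bigoplus_{\ell\geq2}\hbar^\ell V_\ell$, which is contained in $\hbar\CB_++\CB_+^2$. Conversely, $\hbar\CB_++\CB_+^2$ lies in $\hbar^2\tilde\CA$, so it is killed by $\gamma$. Together with Proposition~\ref{proposition:classical}, this gives isomorphisms
\begin{equation}\label{eq:linearization}
\hn^T\xleftarrow{\ \gamma\ }\CB_+/(\hbar\CB_++\CB_+^2)\xrightarrow{\ \bar\nu\ }\CS_+/\CS_+^2.
\end{equation}
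The class of $fm_\dd$ is sent to $\kappa(f)$ on the left and to the class of $f\Phi_\dd$ on the right. The functions $f\Phi_\dd$ generate $\CS$, so $\kappa$ has image $\hn_\dd^T$ and the stated kernel.

Let $b,b'\in\CB_+$. Since $\CB/\hbar\CB\cong\CS$ is commutative, $[b,b']=\hbar b''$ for some $b''\in\CB_+$. On the one hand,
\[
\gamma(b'')=\bigl([\hbar^{-1}b,\hbar^{-1}b']\bmod\hbar\bigr)=[\gamma(b),\gamma(b')].
\]
On the other hand, $\bar\nu(b'')=\{\bar\nu(b),\bar\nu(b')\}$ by Lemma~\ref{lemma:poisson}. So $\hn^T$ is closed under commutators, and \eqref{eq:linearization} identifies its bracket with the one induced by \eqref{eq:bracket}.

Finally, $\CS_+/\CS_+^2\cong\hn^T$ is a free $\kk$-module. It embeds in its extension of scalars to $K$, and hence in $\fp$ by Proposition~\ref{proposition:indecomposable}.
\end{proof}

\begin{corollary}\label{corollary:all_tori}
Let $T$ be arbitrary. Let $T_1=T\times\BoC^*$, where the new factor adds a parameter $t$ to the weight of every loop of $Q$. Then $T_1$ is admissible, $\hn^T=\hn^{T_1}/t\,\hn^{T_1}$ as Lie algebras, and $\CA^T=\bfU_\kk(\hn^T)$. The map $\kappa$ for $T$ is onto $\hn^T_\dd$, and its kernel is obtained from the kernel for $T_1$ by setting $t=0$.
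\end{corollary}
\begin{proof}
The statements on $\hn^T$ and $\kappa$ follow from Theorem~\ref{theorem:model}, Theorem~\ref{theorem:known}(3) and the right exactness of base change. The morphism $\bfU_\kk(\hn^T)\to\CA^T$ is bijective by Theorem~\ref{theorem:known}(2) and the PBW theorem.
\end{proof}

\begin{example}
Let $Q$ have $n$ arrows $1\to2$, and let $T$ be trivial. Then $\Phi_{\alpha_1+\alpha_2}=(x_2-x_1)^{-n}$ and $r(x_1,x_2)=n/(x_2-x_1)$. Hence $\hn_{\alpha_1+\alpha_2}\cong\BoQ[x_1,x_2]/(x_2-x_1)^n$, and
\[
[\kappa(f),\kappa(g)]=\kappa\bigl(n(x_2-x_1)^{n-1}f(x_1)g(x_2)\bigr).
\]
\end{example}

\begin{remark}\label{remark:shuffle}
The polynomial $\xi(\hbar^{-1}m_\dd)$ is divisible by $\hbar^{\sum_id_i-1}$. So at $\hbar=0$ the shuffle morphism vanishes on $\hn^T_\dd$ whenever $\sum_id_i\geq2$. This is why we divide by a power of $\hbar$ in \eqref{eq:nu}.
\end{remark}

\section{Expansion of the bracket along the less perverse filtration}

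In this section $T$ is arbitrary.

\subsection{The lowering operator}

The action of $\mathrm B\mathbf G_{\mathrm m}$ on the stack of representations gives a coaction $\CA^T\to\BoQ[\varepsilon]\otimes\CA^T$. The lowering operator $\partial$ is the coefficient of $\varepsilon$; see \cite{DavAff} and \cite[\S5.2]{HJ}. On tautological classes the coaction translates all variables by $\varepsilon$. Thus $\partial(fb)=(\partial f)b+f\,\partial b$, where $\partial f=\sum_x\partial f/\partial x$.

The operator $\partial$ comes from a morphism $\mathtt{JH}_*\varphi\BoQ^{\mathrm{vir}}\to\mathtt{JH}_*\varphi\BoQ^{\mathrm{vir}}[-2]$. The target lies in perverse degrees $\geq3$, so $\partial$ kills $\fn^T$, as in \cite[Lemma~5.3]{HJ}. It follows that $\partial$ acts on $\hn^T_\dd=\fn^T_\dd[z]$ as $\partial/\partial z$, with kernel $\fn^T_\dd$.

\begin{lemma}\label{lemma:translation}
We have $\partial\kappa(f)=\kappa(\partial f)$. The BPS cohomology $\fn^T_\dd$ is the image under $\kappa$ of the ring $\Lambda^\circ_\dd\subset\Lambda_\dd$ of translation invariant polynomials.
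\end{lemma}
\begin{proof}
As $\kappa$ is onto, $\hn^T_\dd$ vanishes in weights below that of $\one_\dd$. So $\partial\one_\dd=0$, which gives the formula and the inclusion $\kappa(\Lambda_\dd^\circ)\subset\fn^T_\dd$. Equality follows from $\Lambda_\dd=\Lambda_\dd^\circ[z]$.
\end{proof}

\subsection{The higher brackets}

\begin{theorem}\label{theorem:expansion}
The operations $B_k$, $L$ and $M$ preserve $\fn^T$, and they satisfy \eqref{eq:expansion} and \eqref{eq:recursion}.
\end{theorem}
\begin{proof}
The classes $L$ and $M$ are translation invariant, so they preserve $\fn^T$ by Lemma~\ref{lemma:translation}.

Write $\hn^T_\dd\otimes\hn^T_\ee=(\fn^T_\dd\otimes\fn^T_\ee)[z_1,z_2]$, and let $\beta$ be the bracket map from this space to $\hn^T_{\dd+\ee}$. The map $\beta$ is $\Lambda_{\dd+\ee}$-linear, where $f$ acts on the source through $f(I\sqcup J)\in\Lambda_\dd\otimes\Lambda_\ee$. It also intertwines $\partial/\partial z_1+\partial/\partial z_2$ with $\partial$. For admissible $T$, both facts are visible in \eqref{eq:bracket}, since $\Phi$ and $r$ are translation invariant. They follow for all $T$ by Corollary~\ref{corollary:all_tori}.

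Put $w=z_1-z_2$. By \eqref{eq:Bk}, $B_k(v,v')=\beta(w^k\,v\otimes v')$. This class is killed by $\partial$, so it lies in $\fn^T$. The element $z\in\Lambda_{\dd+\ee}$ acts on the source as $(\abs{\dd}z_1+\abs{\ee}z_2)/\abs{\dd+\ee}$. Therefore
\begin{equation}\label{eq:barycentre}
z_1=z+\frac{\abs{\ee}}{\abs{\dd+\ee}}\,w,\qquad z_2=z-\frac{\abs{\dd}}{\abs{\dd+\ee}}\,w.
\end{equation}
Substituting this in $[vu^m,v'u^n]=\abs{\dd}^m\abs{\ee}^n\beta(z_1^mz_2^n\,v\otimes v')$ gives \eqref{eq:expansion}. We also deduce from \eqref{eq:barycentre} that
\begin{align*}
L(I\sqcup J)&=L(I)+L(J)+\frac{\abs{\ee}\,(\eta\cdot\dd)-\abs{\dd}\,(\eta\cdot\ee)}{\abs{\dd+\ee}}\,w,\\
M(I\sqcup J)&=M(I)+M(J)+\frac{\abs{\dd}\abs{\ee}}{\abs{\dd+\ee}}\,w^2.
\end{align*}
Multiplying by $w^k\,v\otimes v'$ and applying $\beta$ gives \eqref{eq:recursion}.
\end{proof}

If $\dd$ and $\ee$ are not proportional, a suitable $\eta$ expresses every $B_k$ in terms of $B_0$ and $L$. Proportional dimension vectors are handled by framing. Let $Q'$ be obtained from $Q$ by adding a vertex $\infty$ and one arrow $\infty\to i$ of weight zero for each $i\in Q_0$. Take $\theta_\infty=1$, and let $\eta$ be the indicator function of $\infty$.

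\begin{corollary}\label{corollary:reconstruction}
The map $[-,\one_{\alpha_\infty}]\colon\hn^T_Q\to\hn^T_{Q'}$ is injective. Consequently, the algebra $\CA^T$ of $Q$ is determined by the $\BoN^{Q'_0}$-graded BPS Lie algebra $\fn^T_{Q'}$ together with the operator $L$.
\end{corollary}
\begin{proof}
Suppose first that $T$ is admissible. Let $\dd\in\BoN^{Q_0}$ be nonzero, and let $y$ be the variable of colour $\infty$. Taking the coefficient of $y^{-1}$ in the expansion at $y=\infty$ defines a map $\CR_{\dd+\alpha_\infty}\to\CR_\dd$. It preserves $\CR_+^2$, because it kills the products in which one factor depends on $y$ alone. It sends $\Lambda_{\dd+\alpha_\infty}\Phi_{\dd+\alpha_\infty}$ into $\Lambda_\dd\Phi_\dd$. Finally, it sends $\{R,\Phi_{\alpha_\infty}\}=R\sum_x(y-x)^{-1}$ to $(\sum_id_i)R$. So $[-,\one_{\alpha_\infty}]$ has a $\kk$-linear left inverse. This property survives specialization to any $T$.

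For $b,b'\in\hn^T_Q$, the element $[b,b']$ is thus characterized by
\[
[[b,b'],\one_{\alpha_\infty}]=[b,[b',\one_{\alpha_\infty}]]-[b',[b,\one_{\alpha_\infty}]].
\]
Apart from $[b,b']$ itself, each bracket here pairs dimension vectors $\dd,\ee$ with $\eta\cdot\dd=0$ and $\eta\cdot\ee=1$. By Theorem~\ref{theorem:expansion}, such brackets are expressed in terms of $B_0$ and $L$.
\end{proof}

This may be compared with the generation of the Maulik--Okounkov Yangian by its Lie algebra and tautological classes \cite[\S5.5]{MO}.

\begin{remark}\label{remark:2CY}
The proof of Theorem~\ref{theorem:expansion} uses only that $\fn[u]$ is stable under commutators and tautological classes, and that the bracket is compatible with these classes and with $\partial$. It applies to any $2$-Calabi--Yau category with these properties. For results in this direction on symplectic surfaces and Higgs bundles, see \cite{DHKSV}. We do not know a closed formula for $B_1$ in that generality.
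\end{remark}

\section{Comparison of the CoHA with its degeneration}

In this section $\hn$, $\fn$ and $B_k$ refer to the trivial torus. By Corollary~\ref{corollary:all_tori} and Lemma~\ref{lemma:translation}, the class $\one_\dd$ lies in $\fn_\dd$, and it is nonzero exactly when $\dd$ is a positive root.

\subsection{Brackets with a simple root}

When one dimension vector is simple, the bracket has a polynomial formula. It is analogous to the formulas for length one Hecke operators in \cite{MMSV}.

\begin{proposition}\label{proposition:hecke}
Let $i\in Q_0$, $\dd\neq0$, $X=X_{\dd+\alpha_i}$ and $k\geq0$. Then
\[
h_k=\sum_{x\in X\text{ of colour }i}\frac\partial{\partial y}\Bigl[(y-z)^k\prod_{x'\in X\smallsetminus\{x\}}(y-x')^{-(\alpha_i,\alpha_{x'})}\Bigr]_{y=x}
\]
is a polynomial, and $B_k(\one_{\alpha_i},\one_\dd)=c\,\kappa(h_k)$ for some $c\in\BoQ^\times$. If $i$ has no loops, then $h_k$ is the coefficient of $y^{-1}$ in the expansion at infinity of $(y-z)^k\prod_{x'\in X}(y-x')^{-(\alpha_i,\alpha_{x'})}$.
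\end{proposition}
\begin{proof}
We first work with an admissible torus. Let $y$ have colour $i$ and let $f\in\BoQ[y]$. Put
\[
G(y)=\prod_{x'\in X}\phi(y,x')^{-1},\qquad G_x(y)=\prod_{x'\neq x}\phi(y,x')^{-1}.
\]
For $x$ of colour $i$ we have $\Phi(X\smallsetminus\{x\})=\Phi(X)G_x(x)$. With sums over these $x$, formula \eqref{eq:bracket} gives
\[
\{f,\Phi_\dd\}=-\Phi(X)\sum_xf(x)G_x'(x),\qquad f'\cdot\Phi_\dd=\Phi(X)\sum_xf'(x)G_x(x).
\]
Thus $\{f,\Phi_\dd\}\equiv h\,\Phi(X)$ modulo $\CR_+^2$, where $h=-\sum_x(fG_x)'(x)$.

The only poles of $G$ are at the variables $x$ of colour $i$, and
\[
G(y)=-G_x(y)\,(y-x)^{-2}\prod_{a\colon i\to i}\bigl(t_a^2-(y-x)^2\bigr).
\]
So the sum of the residues of $fG$ is $h\prod_{a\colon i\to i}t_a^2$. This sum is also the coefficient of $y^{-1}$ in the expansion of $fG$ at infinity, which is a polynomial. The only possible denominators of $h$ are differences of variables, and these are coprime to the $t_a$. Hence $h$ is a polynomial, and $[\kappa(f),\one_\dd]=\kappa(h)$ by Theorem~\ref{theorem:model}.

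Now set all $t_a=0$. Then $G_x(y)$ becomes $\pm\prod_{x'\neq x}(y-x')^{-(\alpha_i,\alpha_{x'})}$, with a sign independent of $x$. By \eqref{eq:barycentre}, $w$ is a nonzero multiple of $z_1-z$. By $\Lambda_{\dd+\alpha_i}$-linearity we may take $f=(y-z)^k$, which gives the result.
\end{proof}

\begin{lemma}\label{lemma:first_nonzero}
\begin{enumerate}
\item Suppose that $i$ has no loops, that $\dd\neq0$, that $\dd+\alpha_i$ is a root, and that $p=(\alpha_i,\dd)\geq0$. Then $B_k(\one_{\alpha_i},\one_\dd)$ is zero for $k\leq p$ and nonzero for $k=p+1$.
\item If $i$ has a loop, then $B_0(\one_{\alpha_i},\one_{\alpha_i})=0$ and $B_1(\one_{\alpha_i},\one_{\alpha_i})\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The expansion in Proposition~\ref{proposition:hecke} begins with $y^{k-p-2}$. So $h_k=0$ for $k\leq p$ and $h_{p+1}=1$. We have $\kappa(1)=\one_{\dd+\alpha_i}\neq0$.

(2) The first claim follows from antisymmetry. Let $g=g_i$. A direct computation gives $h_1=2g(x_1-x_2)^{2g-2}$. In dimension $2\alpha_i$, the space $\CR_+^2$ consists of the symmetric polynomials. If all loops have weight $t$, the kernel of $\kappa$ is therefore generated by $(t^2-(x_1-x_2)^2)^g$. For the trivial torus it is generated by $(x_1-x_2)^{2g}$, so $\kappa(h_1)\neq0$.
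\end{proof}

\begin{lemma}\label{lemma:loops}
Suppose that $Q$ has either one vertex $i$ with $g\geq2$ loops, or two adjacent vertices $i,j$ with exactly one loop each. Then $B_k\neq0$ for all $k$.
\end{lemma}
\begin{proof}
Let $n\geq4$. In the first case, put $X=X_{n\alpha_i}$ and $c=2g-2$, and let $\Gamma$ be the complete graph on $X$. In the second case, put $X=X_{n(\alpha_i+\alpha_j)}$ and $c=-(\alpha_i,\alpha_j)$, and let $\Gamma$ be the complete bipartite graph joining the two colours. In both cases $c\geq1$ and $\Gamma$ is regular, of valency $D=n-1$ or $D=n$ respectively. The function $\phi(x,y)$ has degree $-c$ on the edges of $\Gamma$ and degree $0$ on the other pairs.

Consider a partition of $X$ into at least two blocks, other than a singleton and its complement. It cuts at least $2D-2$ edges. Indeed, it can be coarsened to two blocks, the smaller of which has size $s\geq2$. These cut $s(n-s)$ edges in the first case, and at least $ns-s^2/2$ edges in the second.

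We claim that $\kappa$ is injective on polynomials in $X$ of degree less than $\min(2cD-2c,\ cD+n-1)$. By Corollary~\ref{corollary:all_tori}, it suffices to prove this for an admissible torus. Let $h$ be homogeneous of such a degree, with $\kappa(h)=0$. Then $h\Phi(X)$ is a sum of functions \eqref{eq:RF} with at least two nonempty blocks. In each of them, $\deg F$ is $\deg h$ minus $c$ times the number of cut edges. By the previous paragraph,
\[
h\,\Phi(X)=\sum_{l\in Q_0}\ \sum_{x\text{ of colour }l}F_l(x,X\smallsetminus\{x\})\,\Phi(X\smallsetminus\{x\}),\qquad\deg F_l=\deg h-cD<n-1.
\]
Set two variables of colour $l$ equal. The left side vanishes, and only two equal terms remain on the right. Thus $F_l(x,X\smallsetminus\{x\})$ vanishes whenever $x$ equals one of the $n-1$ other variables of colour $l$. The degree bound forces $F_l=0$, which proves the claim.

For fixed $k$ and large $n$, the claim applies to the polynomial $h_k$ of Proposition~\ref{proposition:hecke}, which has degree $cD+k-1$. It remains to see that $h_k\neq0$. Set one variable of colour $i$ equal to $1$ and all other variables equal to $0$. Then $0<z<1$. The distinguished variable contributes the derivative of $(y-z)^ky^{cD}$ at $y=1$, which is positive. The other terms vanish, since the functions being differentiated have a zero of order at least $2$ at $y=0$.
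\end{proof}

\subsection{The finite, tame and wild cases}

\begin{theorem}\label{theorem:trichotomy}
Let $Q$ be connected. If $Q$ is Dynkin, then $B_k=0$ for $k\geq1$. If $Q$ is extended Dynkin, then $B_1\neq0$ and $B_k=0$ for $k\geq2$. Otherwise $B_k\neq0$ for every $k$.
\end{theorem}
\begin{proof}
The space $\fn_\dd$ lies in weights between $\langle\dd,\dd\rangle-1$ and $0$, and $B_k$ raises the weight by $k$. If $Q$ is Dynkin, then $\fn$ lies in weight $0$, which gives the first claim.

If $Q$ is extended Dynkin, then $\fn$ lies in weights $-1$ and $0$. So $M$ acts by zero, and $B_k=0$ for $k\geq2$ by \eqref{eq:recursion}. For the Jordan quiver, $B_1\neq0$ by Lemma~\ref{lemma:first_nonzero}(2). For the others, apply Lemma~\ref{lemma:first_nonzero}(1) to any vertex $i$ and the minimal imaginary root $\dd$, for which $p=0$.

Suppose that $Q$ is of neither type. If every vertex has a loop, then $Q$ has a full subquiver as in Lemma~\ref{lemma:loops}, and we are done. Otherwise let $i$ be a vertex without loops, and let $s_i$ be its reflection. The matrix of $(-,-)$ is indecomposable, has nonpositive off-diagonal entries, and has a negative eigenvalue. By the Perron--Frobenius theorem, there is $\ee\in\BoN^{Q_0}$ with full support such that $(\ee,\alpha_j)<0$ for all $j$. For $n\geq2$, both $n\ee$ and $n\ee+\alpha_i$ lie in the fundamental region, so they are imaginary roots \cite{Kac}. Hence $\dd=s_i(n\ee+\alpha_i)$ and $\dd+\alpha_i=s_i(n\ee)$ are positive roots, and
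\[
p=(\alpha_i,\dd)=-n(\alpha_i,\ee)-2\geq n-2.
\]
By Lemma~\ref{lemma:first_nonzero}(1), $B_{p+1}$ is nonzero on $\fn_{\alpha_i}\otimes\fn_\dd$. The vectors $\alpha_i$ and $\dd$ are not proportional. The first recursion in \eqref{eq:recursion} then shows that $B_k$ is nonzero on this space for all $k\leq p+1$. We conclude by letting $n$ grow.
\end{proof}

\begin{corollary}\label{corollary:nontrivial}
For connected $Q$, the $\BoN^{Q_0}\times\BoZ$-graded algebras $\CA$ and $\Gr^{\FL}\CA$ are isomorphic if and only if $Q$ is Dynkin.
\end{corollary}
\begin{proof}
If $Q$ is Dynkin, then \eqref{eq:HJ} has no lower terms, so $\CA=\bfU(\hn)\cong\Gr^{\FL}\CA$ by \cite[Theorem~1.1]{HJ}.

Suppose that $Q$ is not Dynkin. Lemma~\ref{lemma:first_nonzero} and the preceding proof provide a vertex $i$ and a root $\dd$ such that $B_0(\one_{\alpha_i},\one_\dd)=0$ but $B_k(\one_{\alpha_i},\one_\dd)\neq0$ for some $k$. Let $Z\subset\CA$ be the centralizer of $\CA_{\alpha_i}=\BoQ[u]\one_{\alpha_i}$, and let $Z'\subset\Gr^{\FL}\CA$ be the centralizer of $(\Gr^{\FL}\CA)_{\alpha_i}$. A graded isomorphism would identify $Z$ with $Z'$.

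The filtration $\FL$ is multiplicative, so $\Gr^{\FL}Z\subset Z'$. It starts in degree $0$, and $\fn\subset\FL^0\CA$. By \eqref{eq:HJ}, the class $\one_\dd$ lies in the degree $0$ part of $Z'$. By \eqref{eq:expansion}, $[\one_{\alpha_i}u^k,\one_\dd]\neq0$, so $\one_\dd$ does not lie in $Z\cap\FL^0\CA$, which is the degree $0$ part of $\Gr^{\FL}Z$. The bigraded pieces of $\CA$ are finite-dimensional. Hence $Z$ has strictly smaller dimension than $Z'$ in the bidegree of $\one_\dd$, and there is no graded isomorphism.
\end{proof}

\end{document}
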